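\documentclass{amsart}
\usepackage{amssymb,amsmath,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\makeatletter\let\c@equation=\c@theorem\makeatother
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\operatorname{K}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Cok}{\operatorname{Cok}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Units in algebraic K-theory and the cokernel of $J$}
\author{Claude}
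\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the trace in negative topological cyclic homology of the K-theory classes that come from the units of a connective ring spectrum. The formula refines Schlichtkrull's description of the ordinary trace as multiplication by $\eta$. We use it to determine the kernel of $\pi_*BGL_1(R)\to \K_*(R)$ when $R$ is the sphere spectrum or the group ring of a connected $E_\infty$ group. In particular, the Hatcher--Waldhausen map is injective on all homotopy groups, and at odd primes $B\Cok J$ is a retract of $A(*)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a connective ring spectrum. Its units $GL_1(R)$ are the automorphisms of the free module of rank one, so there is a natural map $BGL_1(R)\to \K(R)$. Sending $x$ to the unit $1+x$, we obtain for $n\geq 1$ a homomorphism
\begin{equation}\label{umap}
u\colon \pi_nR\cong\pi_{n+1}BGL_1(R)\to \K_{n+1}(R).
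\end{equation}
For commutative $R$, Schlichtkrull \cite{Sch} proved that the composition
$$
BGL_1(R)\to \K(R)\to\THH(R)\to\Omega^\infty(R)
$$
is given by the action of the Hopf map $\eta$ on the spectrum of units. The case of the sphere spectrum $\Sph$ goes back to B\"okstedt and Waldhausen \cite{BW}. It follows that $u(x)\neq 0$ whenever $n\geq 2$ and $\eta x\neq 0$. This criterion says nothing about odd torsion, or about any other class killed by $\eta$. Our aim is to replace it by an exact one.

The first step is to take the action of the circle group $\T$ into account. A class $x\in\pi_nR$ has cyclic powers $P_k(x)\in\pi_n\THH(R)^{hC_k}$, and there are transfers $V_k\colon\Sigma\THH(R)^{hC_k}\to\THH(R)^{h\T}$. Both are recalled in Section \ref{tracesection}.

\begin{theorem}\label{formulatheorem}
Let $R$ be a connective ring spectrum, not necessarily commutative, and let $x\in\pi_nR$ with $n\geq1$. The trace of $u(x)$ in $\pi_{n+1}\THH(R)^{h\T}$ is
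$$
\sum_{k\geq 1}V_kP_k(x).
$$
\end{theorem}

If $n\geq2$, only the first term survives in $\pi_{n+1}\THH(R)$, and for commutative $R$ it maps to $\eta x$. Keidar and Ragimov \cite[Proposition 3.2.9]{KR} have given an equivariant refinement of a different kind: the $\T$-equivariant dimension of invertible objects is the action of the circle transfer on the Picard spectrum. Theorem \ref{formulatheorem} is expressed in the additive structure of $R$, and this is what allows us to decide when the trace vanishes.

Write $G=GL_1(\Sph)$ and $A(*)=\K(\Sph)$. The cofibre of the unit $\iota\colon\Sph\to\K(\Sph)$ is the smooth Whitehead spectrum $\Wh$. Let $\im J_n\subseteq\pi_n\Sph$ be the image of $J\colon\pi_nO\to\pi_n\Sph$. Our main result is the following.

\begin{theorem}\label{maintheorem}
Let $x\in\pi_n\Sph$ with $n\geq1$.
\begin{enumerate}
\item[(i)] The class $u(x)$ vanishes in $\pi_{n+1}\Wh$ if and only if $x\in\im J_n$.
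\item[(ii)] The kernel of $u\colon\pi_{n+1}BG\to\K_{n+1}(\Sph)$ is
$$
\begin{cases}
\im J_n,& n\equiv 1,3\pmod 8,\\
2\cdot\im J_n,& n\equiv 7\pmod 8,\\
0,&\text{otherwise.}
\end{cases}
$$
For $n\geq2$ this says that $u(x)=0$ if and only if $x\in\im J_n$ and $\eta x=0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{hwcorollary}
The Hatcher--Waldhausen map $G/O\to\Omega^{\infty+1}\Wh$ is injective on all homotopy groups.
\end{corollary}

B\"okstedt \cite{Bo} proved that this map is a rational equivalence. Rognes \cite{Ro1} showed by calculation that at the prime $2$ it is $8$-connected, and injective in a further range of low degrees. At odd primes, Rognes \cite{Ro2} and Blumberg and Mandell \cite{BM1} found a shifted copy of the cokernel of $J$ in $\K_*(\Sph)$. To our knowledge it was not known that the units account for such a copy.

Theorem \ref{maintheorem} shows that $BG\to A(*)$ has no left inverse, so there is no determinant for the sphere spectrum. A determinant does exist on the cokernel of $J$.

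\begin{theorem}\label{retracttheorem}
Let $\Cok J$ be the cokernel of $J$ space at a prime $p$.
\begin{enumerate}
\item[(i)] For every $p$, the map $\Cok J\to G\to\Omega A(*)\to\Omega^{\infty+1}\Wh$ has a left homotopy inverse.
\item[(ii)] For odd $p$, the map $B\Cok J\to BG\to A(*)$ has a left homotopy inverse.
\end{enumerate}
\end{theorem}

We also settle the connected case of the example of group rings in \cite[\S1]{Sch}.

\begin{theorem}\label{groupringtheorem}
Let $\Gamma$ be a connected $E_\infty$ group and $\Sph[\Gamma]=\Sigma^\infty(\Gamma_+)$. For $n\geq1$ the kernel of
$$
u\colon\pi_n\Sph\oplus\pi_n^s(\Gamma)=\pi_n\Sph[\Gamma]\to\pi_{n+1}A(B\Gamma)
$$
is the subgroup of $\pi_n\Sph$ described in Theorem \ref{maintheorem}(ii). In particular, $u$ is injective on the reduced stable homotopy of $\Gamma$.
\end{theorem}

\begin{example}
Multiplication by $\eta$ detects no odd torsion. By Theorem \ref{maintheorem}, every odd torsion class in $\pi_*\Sph$ outside the image of $J$ is non-zero in $\K_{*+1}(\Sph)$. By Theorem \ref{groupringtheorem}, all of $\pi_*^s(\mathbb CP^\infty)$ injects into $\pi_{*+1}A(K(\Z,3))$.
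\end{example}

Multiplication by $\eta$ also underlies the known restrictions on Lagrangian homotopy spheres. Let $\Theta_n$ be the group of homotopy $n$-spheres and $bP_{n+1}$ the subgroup of those that bound parallelizable manifolds. Inserting Theorem \ref{maintheorem} into an argument of \'Alvarez-Gavela \cite{AG} gives the following.

\begin{corollary}\label{lagrangiancorollary}
Let $\Sigma_0,\Sigma_1$ be homotopy $n$-spheres, $n\geq5$, and suppose that $\Sigma_0$ embeds as a Lagrangian in $T^*\Sigma_1$. Then, suitably oriented, they agree in $\Theta_n/bP_{n+1}$. If $n$ is even, they are diffeomorphic.
\end{corollary}

In odd dimensions, results of this kind are due to Abouzaid \cite{Ab} and Ekholm, Kragh and Smith \cite{EKS}. In general the difference was known to be a multiple of $\eta$. See \cite{AG}, which also discusses the work of Porcelli--Smith and of Abouzaid--\'Alvarez-Gavela--Courte--Kragh, and which lists $n=10$ as the first open case.

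\begin{remark}
We do not determine the kernel of $u$ for an arbitrary ring spectrum. Nor do we claim that Theorem \ref{retracttheorem}(ii) holds for $p=2$, that the left inverses are infinite loop maps, or that the Hatcher--Waldhausen map is split on the infinite cyclic summands of $\pi_*(G/O)$.
\end{remark}

The proof of Theorem \ref{maintheorem} has three parts. First, the Segal conjecture provides a map $\lambda\colon\K(\Sph)\to\Sigma\Sph_p$, and Theorem \ref{formulatheorem} expresses $\lambda u$ as a sum of power operations. The model for this is the integral logarithm of Oliver and Taylor \cite{Ol}. Second, we show that the partial sums are $v_h$-periodic equivalences for all $h\geq2$: in Morava E-theory they act by $1-p^{h-1}$. Here we follow Rezk \cite{Re} in using the Bousfield--Kuhn functor to analyse a logarithm. Third, we prove that a self-map of $\Cok J$ which is a $v_h$-periodic equivalence for every $h$ is an equivalence.

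Theorem \ref{formulatheorem} is proved in Section \ref{tracesection}. Section \ref{logsection} contains the first of the three parts, and Section \ref{periodicsection} the other two. In Section \ref{spheresection} we deduce the results on the sphere spectrum, and in Section \ref{groupsection} we treat group rings.

\subsection{Notation and conventions}
We work in the $\infty$-categories of spaces and spectra. Ring spectra are $E_1$, and group actions are Borel. For cyclotomic spectra we follow \cite{NS}. Thus the image of the trace $\K(R)\to\THH(R)^{h\T}$ is equalized, for each prime $p$, by the Frobenius map and the canonical map
$$
\varphi_p,\ \can_p\colon\THH(R)^{h\T}\to(\THH(R)^{tC_p})^{h\T},
$$
where $\T/C_p$ is identified with $\T$. Norm maps are denoted by $N$, and $\Sph_p$ is the $p$-completion of $\Sph$. The isomorphism in (\ref{umap}) involves a sign depending only on $n$, which we fix in the proof of Theorem \ref{formulatheorem}.

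\section{Cyclic powers and the trace of a unit}\label{tracesection}

In this section we prove Theorem \ref{formulatheorem}. The formula is an analogue of the expansion of $d\log(1+x)$ in the de Rham--Witt complex, compare \cite{GH}.

\subsection{Transfers}
Let $X$ be a spectrum with a $\T$-action. The Pontryagin--Thom collapse for $\T/C_k$ is a stable $\T$-map $S^1\to(\T/C_k)_+$. Mapping it into $X$ gives the transfer
$$
V_k\colon\Sigma X^{hC_k}\to X^{h\T}.
$$
We use three standard properties.
\begin{itemize}
\item[(V1)] The map $V_{pk}$ for $X$ is the map $V_k$ for the $\T/C_p$-spectrum $X^{hC_p}$.
\item[(V2)] If $X=\T_+\wedge_{C_k}Y$, then $V_k$ restricts to an equivalence $\Sigma Y^{hC_k}\simeq X^{h\T}$.
\item[(V3)] We have $V_k\circ N\simeq N\circ\pr$, where $\pr\colon\Sigma X_{hC_k}\to\Sigma X_{h\T}$ is the projection.
\end{itemize}
Connes' operator $d\colon\pi_nX\to\pi_{n+1}X$ is $V_1$ followed by the forgetful map. If the action is trivial, $d$ is multiplication by $\eta$.

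\subsection{Cyclic powers}
The cyclic bar construction provides $C_k$-maps $R^{\wedge k}\to\THH(R)$. For a based space $Y$ and a map $x\colon\Sigma^\infty Y\to R$, let $P_k(x)$ be the composition
$$
\Sigma^\infty Y\xrightarrow{\ \Delta\ }(\Sigma^\infty Y^{\wedge k})^{hC_k}
\xrightarrow{x^{\wedge k}}(R^{\wedge k})^{hC_k}\to\THH(R)^{hC_k}.
$$
The Frobenius map is the realization of the Tate diagonals $R^{\wedge k}\to(R^{\wedge pk})^{tC_p}$. On suspension spectra these are induced by the diagonals of spaces \cite[\S III.2 and Lemma IV.3.1]{NS}. Hence
\begin{equation}\label{frobeniusequation}
\varphi_pP_k(x)\simeq\can_pP_{pk}(x)\colon\quad\Sigma^\infty Y\to(\THH(R)^{tC_p})^{hC_k}.
\end{equation}

\subsection{The universal example}
Let $A=\bigvee_{k\geq0}\Sigma^\infty S^{nk}$ be the free ring spectrum on a class $t$ of degree $n\geq1$. It is the suspension spectrum of a free pointed monoid, and its cyclic bar construction splits by word length (see \cite{HM} for pointed monoids):
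$$
\THH(A)\simeq\Sph\vee\bigvee_{k\geq1}X_k,\qquad X_k=\T_+\wedge_{C_k}\Sigma^\infty(S^n)^{\wedge k}.
$$
The Frobenius $\varphi_p$ takes $X_k$ to $X_{pk}^{tC_p}$. Since $X_k$ is $(nk-1)$-connected, the wedge is also a product, and it remains so after taking homotopy fixed points or Tate constructions. The classes $w_k=V_kP_k(t)\in\pi_{n+1}X_k^{h\T}$ therefore define an element $w\in\pi_{n+1}\THH(A)^{h\T}$.

A class $x\in\pi_nR$ determines a ring map $A\to R$, and the series in Theorem \ref{formulatheorem} is by definition the image of $w$. In each Postnikov approximation $(\tau_{\leq l}\THH(R))^{h\T}$ it equals all its sufficiently long partial sums, again by the connectivity of the $X_k$.

\begin{proof}[Proof of Theorem \ref{formulatheorem}]
By naturality we may take $R=A$ and $x=t$. Let $z$ be the trace of $u(t)$, with components $z_k$ in $X_k^{h\T}$. The component in $\Sph^{h\T}$ is zero, by naturality for the map $A\to\Sph$ that kills $t$.

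By (V2), the group $\pi_{n+1}X_1^{h\T}$ is infinite cyclic on $w_1$. Modulo torsion, so is $H_{n+1}\THH(A)$: the only other contribution is $H_2X_2=\Z/2$ when $n=1$. Now $A\simeq\Sph[\Omega S^{n+1}]$, with $1+t$ corresponding to a generator of $\pi_n\Omega S^{n+1}$. Under this equivalence the class underlying $z$ is the inclusion of the constant loops in the free loop space of $S^{n+1}$ \cite[\S\S3--4]{Sch}. Evaluation takes it to a generator of $H_{n+1}S^{n+1}$. Hence $z_1=\pm w_1$, and we normalize (\ref{umap}) so that $z_1=w_1$.

By (\ref{frobeniusequation}) and (V1) we have $\varphi_pw_k=\can_pw_{pk}$. Moreover, $X_k^{tC_p}=0$ if $p\nmid k$, because $C_p$ then acts freely on $\T/C_k$. So $\varphi_pw=\can_pw$ for all $p$. The same holds for $z$, and hence for $y=z-w$.

We have $y_1=0$. Let $k\geq2$ and assume that $y_l=0$ for $l<k$. Then $\can_py_k=0$ for every $p$, since it equals $\varphi_py_{k/p}$ if $p\mid k$ and lies in the zero group otherwise. The spectrum $X_k^{t\T}\simeq\Sigma(\Sigma^\infty S^{nk})^{tC_k}$ is the Tate construction of a finite group with bounded below coefficients, so it is the product of its $p$-completions. These are the spectra $(X_k^{tC_p})^{h\T}$ by \cite[Lemma II.4.2]{NS}. Thus $y_k$ vanishes in $X_k^{t\T}$, and it lifts along the norm to $\pi_n(X_k)_{h\T}$. This group is zero because $nk>n$.
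\end{proof}

\begin{corollary}\label{dcorollary}
For $n\geq2$ the trace of $u(x)$ in $\pi_{n+1}\THH(R)$ is $dx$. If $R$ is commutative, its image in $\pi_{n+1}R$ is $\eta x$.
\end{corollary}

\begin{proof}
We have $\pi_{n+1}X_k=0$ for $k\geq2$. In the commutative case, the retraction $\THH(R)\to R$ is equivariant for the trivial action on $R$.
\end{proof}

The second statement is the homotopy group form of the theorem in \cite{Sch}.

\section{The Segal conjecture and a logarithm}\label{logsection}

In this section we construct the map $\lambda$ and compute it on units. We fix a prime $p$ and complete all spectra at $p$. To motivate the construction, consider the necklace polynomials
$$
\theta_0(x)=x,\qquad\theta_j(x)=(x^{p^j}-x^{p^{j-1}})/p^j\quad(j\geq1).
$$
Their sum is the part of the series $-(1-1/p)\log(1-x)$ whose exponents are powers of $p$. We shall lift these polynomials to operations in stable cohomotopy.

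The spectrum $\THH(\Sph)=\Sph$ has trivial $\T$-action. Its Frobenius is the canonical map $\Sph\to\Sph^{hC_p}\to\Sph^{tC_p}$, which is a $p$-adic equivalence by the theorems of Lin and Gunawardena (see \cite[Example II.1.2]{NS}). Let $H$ be $\T$ or $C_{p^j}$ with $j\geq1$, and let $q\colon H\to H/C_p$ be the quotient map. Then
$$
\varphi_p=\can_p\circ q^*\colon\Sph^{h(H/C_p)}\to\Sph^{hH}\to(\Sph^{tC_p})^{h(H/C_p)}
$$
is an equivalence. By \cite[Lemmas II.4.1 and II.4.2]{NS}, the fibre of $\can_p$ is given by the norm map. We obtain equivalences
\begin{equation}\label{segalsplitting}
\begin{aligned}
(N,q^*)&\colon\Sph_{hC_{p^j}}\vee\Sph^{hC_{p^{j-1}}}\xrightarrow{\ \sim\ }\Sph^{hC_{p^j}},\\
(N,q^*)&\colon\Sigma\Sph_{h\T}\vee\Sph^{h\T}\xrightarrow{\ \sim\ }\Sph^{h\T}.
\end{aligned}
\end{equation}
In each case let $\rho$ be the projection onto the first summand. For the trivial group let $\rho$ be the identity. Write $\epsilon\colon\Sph_{hH}\to\Sph$ for the augmentation, and define
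$$
\lambda\colon\K(\Sph)\to\TC(\Sph)\to\Sph^{h\T}\xrightarrow{\ \rho\ }\Sigma\Sph_{h\T}\xrightarrow{\ \epsilon\ }\Sigma\Sph_p.
$$

Let $Q$ be the base point component of $\Omega^\infty\Sph_p$. It is the $p$-primary factor of the base point component of $\Omega^\infty\Sph$. Applying $P_k$ to the tautological map $\Sigma^\infty Q\to\Sph$ gives a based map $P_k\colon Q\to\Omega^\infty\Sph^{hC_k}$. Define
$$
\theta_j=\epsilon\rho P_{p^j}\colon Q\to Q,\qquad\lambda_s=\theta_0+\dots+\theta_s\colon Q\to Q,
$$
so that $\theta_0$ is the identity.

\begin{lemma}\label{recursionlemma}
For $j\geq1$ there is a based homotopy $P_{p^j}\simeq N\rho P_{p^j}+q^*P_{p^{j-1}}$.
\end{lemma}

\begin{proof}
By (\ref{segalsplitting}) we can write $P_{p^j}\simeq N\rho P_{p^j}+q^*g$ for some map $g$. Applying $\can_p$ and using (\ref{frobeniusequation}) gives $\varphi_pP_{p^{j-1}}\simeq\varphi_pg$. Since $\varphi_p$ is an equivalence, $g\simeq P_{p^{j-1}}$.
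\end{proof}

\begin{proposition}\label{logproposition}
The composition $\lambda\iota$ is null. For each $n\geq1$ and all sufficiently large $s$, the endomorphism $\lambda u$ of $\pi_nQ$ is the one induced by $\lambda_s$.
\end{proposition}

\begin{proof}
The unit of $\Sph^{h\T}$ is in the image of $q^*$, which gives the first claim.

Let $x\in\pi_nQ$ and write $k=p^jk'$ with $p\nmid k'$. We claim that $P_k(x)=0$ if $k'>1$. Restriction from $C_k$ to $C_{p^j}$ is injective on the homotopy of $p$-complete homotopy fixed points. As a $C_{p^j}$-map, the diagonal $S^n\to(S^n)^{\wedge k}$ factors through $S^n\to S^{nk'}$ with trivial actions. This map is null, which proves the claim.

Next, (V3) gives $V_{p^j}N\simeq N\pr$, and for $j\geq1$ property (V1) gives $V_{p^j}q^*\simeq q^*V_{p^{j-1}}$. Checking on the two summands in (\ref{segalsplitting}), we find that $\rho V_{p^j}\simeq\pr\circ\rho$. Therefore
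$$
\epsilon\rho V_{p^j}P_{p^j}(x)=\theta_j(x).
$$

It remains to pass to the limit. The groups $\pi_m(\tau_{\leq l}\Sph)^{h\T}$ are finite for $m>0$. So $\pi_{n+1}\Sph^{h\T}$ is their inverse limit, a profinite group in which the series of Theorem \ref{formulatheorem} converges. Give $\pi_n\Sph_{h\T}$ its topology as a finitely generated $\Z_p$-module. Then $(N,q^*)$ induces a continuous bijection of compact Hausdorff groups, and hence a homeomorphism. It follows that $\epsilon\rho$ is continuous. Its target $\pi_nQ$ is finite, so $\lambda u(x)=\lambda_s(x)$ for large $s$. As there are only finitely many $x$, one bound on $s$ works for all of them.
\end{proof}

\section{Periodic homotopy and the cokernel of $J$}\label{periodicsection}

In this section we show that the maps $\lambda_s$ induce equivalences on $\Cok J$. The prime $p$ remains fixed.

For $h\geq1$ let $\Phi_h$ be the Bousfield--Kuhn functor from based spaces to $T(h)$-local spectra \cite{Bou,Ku}. It satisfies $\Phi_h\Omega^\infty\simeq L_{T(h)}$ and preserves fibration sequences, so that it commutes with products and loops. It inverts connected covers, and $\Phi_hY$ vanishes exactly when the $v_h$-periodic homotopy groups of $Y$ vanish. We write $\Sph_{T(h)}$ and $\Sph_{K(h)}$ for the local spheres.

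\subsection{The logarithm in periodic homotopy}
Let $E_h$ be Morava E-theory of height $h$. We use the following facts.
\begin{itemize}
\item[(E1)] For a finite group $H$, the norm $N\colon L_{K(h)}(E_h)_{hH}\to E_h^{hH}$ is an equivalence \cite{HS}.
\item[(E2)] For $H=C_p$, the element $\epsilon N^{-1}(1)\in\pi_0E_h$, known as the cardinality of $BC_p$, equals $p^{h-1}$ \cite[Lemma 5.3.3]{CSY}.
\item[(E3)] An element of $\pi_0\Sph_{T(h)}$ is invertible if its image in $\pi_0E_h$ is invertible \cite[Corollary 5.1.17]{CSY}.
\end{itemize}

\begin{proposition}\label{periodicproposition}
For $h\geq2$ and $s\geq1$, the map $\Phi_h(\lambda_s)$ is an equivalence.
\end{proposition}

\begin{proof}
We have $\Phi_hQ=\Sph_{T(h)}$. Applying $\Phi_h$ to $P_{p^j}$ and to $\rho P_{p^j}$, and extending coefficients to $E_h$, gives elements
$$
a_j\in E_h^0(BC_{p^j}),\qquad b_j\in\pi_0L_{K(h)}(E_h)_{hC_{p^j}}.
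$$
Here $a_0=1$ and $b_0=1$. By Lemma \ref{recursionlemma},
\begin{equation}\label{abequation}
a_j=Nb_j+q^*a_{j-1}\qquad(j\geq1).
\end{equation}

We claim that $a_j=0$ for $j\geq1$. Put $k=p^j$. The group $E_h^0(BC_k)$ is the inverse limit of the groups for the finite skeleta, so it suffices to restrict to the $m$-skeleton $B^{(m)}$. Let $\widetilde B^{(m)}\subset EC_k$ be its preimage, and choose $l$ with $m+l<lk$. The map
$$
\widetilde B^{(m)}_+\wedge S^l\to(S^l)^{\wedge k}
$$
induced by the diagonal is equivariantly null, because its source is a free complex of dimension $m+l$ and its target is $(lk-1)$-connected. The diagonal of an $l$-fold suspension $S^l\wedge Y$ is the smash product of the diagonals of $S^l$ and $Y$. Hence the composition
$$
\Sigma^l\Omega^lQ\to Q\xrightarrow{P_k}\Omega^\infty F(B^{(m)}_+,\Sph_p)
$$
is null. In other words, the second map becomes null after looping $l$ times. It is therefore killed by $\Phi_h$, and the claim follows.

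Now (\ref{abequation}) and (E1) give $b_1=-N^{-1}(1)$ and $b_j=0$ for $j\geq2$. By (E2), the image of $\Phi_h(\lambda_s)\in\pi_0\Sph_{T(h)}$ in $\pi_0E_h$ is
$$
\sum_{j=0}^s\epsilon b_j=1-p^{h-1}.
$$
This is a unit for $h\geq2$, and we conclude by (E3).
\end{proof}

\subsection{Spaces without periodic homotopy}
To return from periodic to ordinary homotopy groups we need a quantitative form of chromatic convergence. The proof is the argument of Hopkins and Ravenel \cite[\S8.6]{Ra}, with the degrees recorded. Let $L_m$ denote localization at $K(0)\vee\dots\vee K(m)$.

\begin{lemma}\label{convergencelemma}
For $m\geq4$, the map $\pi_m\Sph_{(p)}\to\pi_mL_{m-1}\Sph$ is injective.
\end{lemma}

\begin{proof}
Let $D_i$ be the fibre of $\Sph_{(p)}\to L_i\Sph$, and put $D_{-1}=\Sph_{(p)}$. By the localization theorem, the maps $D_i\to D_{i-1}$ are zero in $BP$-homology \cite[\S\S7.5, 8.6]{Ra}. Let $I$ be the fibre of $\Sph_{(p)}\to BP$. Since $BP_*I$ is free over $BP_*$, the maps $I^{\wedge l}\wedge D_i\to I^{\wedge l}\wedge D_{i-1}$ are also zero in $BP$-homology. So the image of any homotopy class under such a map lifts to $I^{\wedge(l+1)}\wedge D_{i-1}$.

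An element of the kernel comes from $\pi_mD_{m-1}$. Lifting $m$ times, we see that it comes from $\pi_m(I^{\wedge m})$. The spectrum $I$ is $(2p-4)$-connected, so this group vanishes for odd $p$. For $p=2$ it is the $m$th tensor power of $\pi_1I$, and its image consists of multiples of $\eta^m=0$.
\end{proof}

\begin{proposition}\label{rigidityproposition}
Let $Y$ be a connected based space whose homotopy groups are finite $p$-groups, and suppose that $\Phi_hY=0$ for all $h\geq1$. Then every based map $Y\to Q$ is zero on $\pi_m$ for $m\geq4$.
\end{proposition}

\begin{proof}
We may replace $Y$ by its $(m-1)$-connected cover. A theorem of Bousfield \cite{Bou} states that a sufficiently highly connected space whose $v_h$-periodic homotopy vanishes for $0\leq h<m$ is $T(h)$-acyclic, hence $K(h)$-acyclic, for $0\leq h<m$. See \cite[Proposition 2.11]{LMMT} for this formulation. The hypothesis for $h=0$ holds because the homotopy groups are $p$-torsion. So the theorem applies to $\tau_{\geq l}Y$ for large $l$.

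If $\pi$ is a finite abelian $p$-group and $l>h$, then $K(\pi,l)$ is $K(h)$-acyclic \cite{RW}. As in \cite[Remark 2.12]{LMMT}, downward induction using the fibration sequences
$$
\tau_{\geq l+1}Y\to\tau_{\geq l}Y\to K(\pi_lY,l),\qquad l\geq m,
$$
shows that $Y$ is $K(h)$-acyclic for $0\leq h<m$. Thus the composition $Y\to Q\to\Omega^\infty L_{m-1}\Sph$ is null, and Lemma \ref{convergencelemma} completes the proof.
\end{proof}

\subsection{The cokernel of $J$}
We take $\Cok J$ to be the base point component of the fibre of $GL_1(\Sph_p)\to GL_1(\Sph_{K(1)})$. It is an infinite loop space. Subtracting $1$ gives a map of spaces $i\colon\Cok J\to Q$. The following facts are classical \cite{Ad}, \cite[Chapters V and VIII]{MQR}.
\begin{itemize}
\item[(J1)] The map $\pi_n\Sph_p\to\pi_n\Sph_{K(1)}$ is onto for $n\geq2$. Its kernel is $\pi_n\Cok J$ for $n\geq1$, and this kernel vanishes for $n\leq5$.
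\item[(J2)] (Sullivan) The map $i$ has a left homotopy inverse $r\colon Q\to\Cok J$.
\end{itemize}
Since $\Sph_{T(1)}=\Sph_{K(1)}$, we have $\Phi_1\Cok J=0$. For $h\geq2$ the spectrum $\Sph_{K(1)}$ is $T(h)$-acyclic, so $\Phi_h(i)$ and $\Phi_h(r)$ are equivalences.

\begin{proposition}\label{cokproposition}
For every $n\geq1$, the composition
$$
\pi_n\Cok J\xrightarrow{\ i\ }\pi_nQ\xrightarrow{\ u\ }\K_{n+1}(\Sph)\xrightarrow{\ \lambda\ }\pi_nQ\xrightarrow{\ r\ }\pi_n\Cok J
$$
is an isomorphism.
\end{proposition}

\begin{proof}
We may assume $n\geq6$. By Proposition \ref{logproposition}, the composition is induced by $f=r\lambda_si$ for some $s\geq1$. Let $Y$ be the base point component of the fibre of $f$. Its homotopy groups are finite $p$-groups. By Proposition \ref{periodicproposition} and the preceding remarks, $\Phi_hY=0$ for all $h\geq1$.

Proposition \ref{rigidityproposition} shows that $Y\to\Cok J\to Q$ is zero on $\pi_n$. As $i$ is injective on homotopy groups, $\pi_nY\to\pi_n\Cok J$ is zero. Hence $f$ is injective on the finite group $\pi_n\Cok J$, and so it is bijective.
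\end{proof}

\section{The sphere spectrum and the Hatcher--Waldhausen map}\label{spheresection}

In this section we prove the results on $\K(\Sph)$ stated in the introduction.

\subsection{The kernel}
Waldhausen \cite[\S3]{Wa} constructed a map of fibration sequences
\begin{equation}\label{waldhausendiagram}
\begin{CD}
G/O @>>> BO @>>> BG\\
@VVV @VVV @VVV\\
\Omega^{\infty+1}\Wh @>>> \Omega^\infty\Sph @>\iota>> A(*)
\end{CD}
\end{equation}
(we suppress translations between components). The left vertical map is the Hatcher--Waldhausen map, and the right one is the inclusion of the units.

Let $d_{\mathbb R}\colon\pi_n\Sph\to\pi_nko$ be the unit map and $e_{\mathbb R}$ the real $e$-invariant. We use the following results of Adams \cite{Ad} and Quillen \cite{Qu}, together with the Adams conjecture.
\begin{itemize}
\item[(J3)] For $n\geq2$, the $p$-primary part of $\ker d_{\mathbb R}$ is $(\im J_n)_{(p)}\oplus\pi_n\Cok J$.
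\item[(J4)] If $n\geq1$ and $d_{\mathbb R}(x)\neq0$, then either $n\equiv1\pmod8$ and $d_{\mathbb R}(\eta x)\neq0$, or $n\equiv2\pmod 8$ and $e_{\mathbb R}(\eta x)\neq0$.
\item[(J5)] Both $d_{\mathbb R}$ and $e_{\mathbb R}$ factor through $\pi_*\Sph\to\K_*(\Z)$.
\item[(J6)] The map $J$ is injective on $\pi_nO$ for $n\equiv0,1\pmod8$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
If $x\in\im J_n$, then $u(x)$ lies in the image of $\iota$ by (\ref{waldhausendiagram}). Conversely, suppose that $u(x)=\iota(y)$. Since $BGL_1(\Z)$ has no higher homotopy groups, $u(x)$ maps to zero in $\K_{n+1}(\Z)$. Hence so does $y$.

If $n=1$, then $\im J_1=\pi_1\Sph$. Moreover $y=0$, by (J5) and the injectivity of $d_{\mathbb R}$ on $\pi_2\Sph$. This proves both parts for $n=1$.

Let $n\geq2$. The trace $\K(\Sph)\to\Sph$ is left inverse to $\iota$, so $y=\eta x$ by Corollary \ref{dcorollary}. Thus $\eta x$ vanishes in $\K_{n+1}(\Z)$, and (J4) and (J5) give $d_{\mathbb R}(x)=0$. Each primary component of $x$ is a multiple of $x$, so we may assume that $x$ is $p$-primary. By (J3) we can write $x=a+c$ with $a\in\im J_n$ and $c\in\pi_n\Cok J$. Both $u(x)$ and $u(a)$ lie in the image of $\iota$, and hence so does $u(c)$. Then $\lambda u(c)=0$ by Proposition \ref{logproposition}, and $c=0$ by Proposition \ref{cokproposition}. This proves (i).

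We have also seen that $u(x)=\iota(\eta x)$ for $x\in\im J_n$ and $n\geq2$. So $u(x)=0$ exactly when $x\in\im J_n$ and $\eta x=0$. To make this explicit, use the formula $\eta J(g)=J(g\circ\eta)$. For $k\geq1$, composition with $\eta$ is onto from $\pi_{8k-1}O=\Z$ to $\pi_{8k}O=\Z/2$, and it is bijective from $\pi_{8k}O$ to $\pi_{8k+1}O$. In all other degrees $n\geq2$ it is zero. Together with (J6) this gives the list in (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{hwcorollary}]
The Hatcher--Waldhausen map is a rational equivalence \cite{Bo}, so an element $v\in\pi_n(G/O)$ in its kernel is torsion. By (J6), the kernel of $\pi_nBO\to\pi_nBG$ is torsion free. Hence $v$ is the image of some $x\in\pi_nG=\pi_{n+1}BG$. By (\ref{waldhausendiagram}), $u(x)$ vanishes in $\pi_{n+1}\Wh$. Theorem \ref{maintheorem}(i) gives $x\in\im J_n$, and so $v=0$.
\end{proof}

\subsection{The determinant}
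For odd $p$ we need the following result of Blumberg and Mandell \cite[Theorem 3.1]{BM1}, see also \cite[\S2]{BM2}. The $p$-completion of $\TC(\Z)$ has a summand equivalent to $\Sigma j$, where $j$ is the connective cover of $\Sph_{K(1)}$. The projection onto this summand is null on $\K(\Z)$.

\begin{lemma}\label{liftlemma}
For odd $p$, the composition $\K(\Sph)\xrightarrow{\lambda}\Sigma\Sph_p\to\Sigma\Sph_{K(1)}$ is null.
\end{lemma}

\begin{proof}
After $p$-completion we have $\TC(\Sph)\simeq\Sph\vee\Sigma\mathbb CP^\infty_{-1}$, where the first summand is the unit \cite{BHM,Ro2}. So the maps $\TC(\Sph)\to\Sigma\Sph_{K(1)}$ that vanish on the unit form the group $W=[\mathbb CP^\infty_{-1},\Sph_{K(1)}]$.

The spectrum $\Sph_{K(1)}$ is the fibre of $\psi^g-1$ on $KU_p$, for a topological generator $g$ of $\Z_p^\times$. Since $KU_p^{-1}(\mathbb CP^\infty_{-1})=0$, the group $W$ consists of the $\psi^g$-invariants in $KU_p^0(\mathbb CP^\infty_{-1})$. The Chern character embeds these invariants in $H^0(\mathbb CP^\infty_{-1};\Q_p)=\Q_p$.

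Let $\omega$ be the composition $\TC(\Sph)\to\TC(\Z)\to\Sigma j\to\Sigma\Sph_{K(1)}$. It is null on $\K(\Sph)$, and in particular it lies in $W$. The map $\TC(\Sph)\to\TC(\Z)$ is $2$-connected \cite{DGM}, so $\omega$ maps $\pi_1$ onto $\Z_p$. Therefore $\omega$ is not divisible by $p$ in $W$, and $W=\Z_p\cdot\omega$. Thus every element of $W$ is null on $\K(\Sph)$. By construction, the map in the lemma is the restriction of an element of $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{retracttheorem}]
Since $\lambda\iota$ is null, $\lambda$ extends over $\Wh$. Looping and composing with $r$ gives a map from the base point component of $\Omega^{\infty+1}\Wh$ to $\Cok J$. By Proposition \ref{cokproposition}, the resulting self-map of $\Cok J$ is an equivalence. This proves (i).

For (ii), let $c$ be the fibre of $\Sph_p\to\Sph_{K(1)}$. By Lemma \ref{liftlemma}, $\lambda$ lifts to a map $\K(\Sph)\to\Sigma c$. As $p$ is odd, $\pi_{-1}c=\pi_0c=0$. By (J1), $\pi_nc=\pi_n\Cok J$ for $n\geq1$. The composition
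$$
B\Cok J\to BG\to A(*)\to\Omega^\infty\Sigma c
$$
is injective on homotopy groups by Proposition \ref{cokproposition}. In each degree the two groups are finite of the same order, so the composition is an equivalence.
\end{proof}

\subsection{Lagrangian homotopy spheres}
Waldhausen's space of stable tubes $\mathcal T_\infty$ is the homotopy pullback of $BG\to A(*)\leftarrow\Omega^\infty\Sph$. The projection $\mathcal T_\infty\to\Omega^\infty\Sph$ is called the derivative. We quote the following from \cite[\S\S1.3, 3]{AG}, which builds on \cite{ACGK}. A Lagrangian embedding $\Sigma_0\subset T^*\Sigma_1$ determines a class $\alpha\in\pi_n\mathcal T_\infty$ whose derivative represents the difference of $\Sigma_0$ and $\Sigma_1$ under the injection $\Theta_n/bP_{n+1}\to\pi_n\Sph/\im J_n$. By \cite{BW}, this derivative is $\eta x$, where $x\in\pi_nBG=\pi_{n-1}\Sph$ is the image of $\alpha$.

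\begin{proof}[Proof of Corollary \ref{lagrangiancorollary}]
Since $x$ comes from $\mathcal T_\infty$, the class $u(x)$ vanishes in $\pi_n\Wh$. By Theorem \ref{maintheorem}(i) we have $x\in\im J_{n-1}$, and so $\eta x\in\im J_n$. This proves the first claim. For even $n$ the group $bP_{n+1}$ is zero, and the $h$-cobordism theorem gives the second.
\end{proof}

\section{Spherical group rings}\label{groupsection}

In this section we prove Theorem \ref{groupringtheorem}. Write $\Gamma=\Omega^\infty M$ for a $0$-connected spectrum $M$. Since everything is natural in $M$, we can use Goodwillie calculus in place of periodic homotopy. We first assume that $M$ is finite, and we fix a prime $p$.

We have $\THH(\Sph[\Gamma])\simeq\Sigma^\infty_+LB\Gamma$, where $L$ denotes the free loop space. Let $\psi$ be the self-map induced by precomposing loops with the map of degree $p$. By \cite{BHM}, \cite[Theorem IV.3.6]{NS}, there is a natural commutative square of $p$-completed spectra
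\begin{equation}\label{bhmsquare}
\begin{CD}
\TC(\Sph[\Gamma]) @>\ell>> \Sigma(\Sigma^\infty_+LB\Gamma)_{h\T}\\
@VVV @VVV\\
\Sigma^\infty_+LB\Gamma @>1-\psi>> \Sigma^\infty_+LB\Gamma,
\end{CD}
\end{equation}
in which the right vertical map is the transfer. As $\Gamma$ is $E_\infty$, multiplication gives a natural map $(LB\Gamma)_{h\T}\to\Gamma$ that restricts to the identity on $\Gamma\subset LB\Gamma$. Composing it with $\ell$ and the cyclotomic trace gives
$$
\lambda_\Gamma\colon\K(\Sph[\Gamma])\to\Sigma\,\Sph_p\wedge\Sigma^\infty\Gamma.
$$
Evaluation of loops gives a second natural map
$$
\tau\colon\K(\Sph[\Gamma])\to\Sigma^\infty_+LB\Gamma\to\Sigma^\infty B\Gamma\to\Sigma M.
$$
Let $\sigma\colon\Gamma\to\Omega^\infty(\Sph_p\wedge\Sigma^\infty\Gamma)$ be the canonical map, and define
$$
\Psi\colon\Omega^\infty\Sigma^\infty\Gamma\xrightarrow{x\mapsto1+x}GL_1(\Sph[\Gamma])\to\Omega^{\infty+1}\K(\Sph[\Gamma])
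\xrightarrow{\lambda_\Gamma+\sigma\tau}\Omega^\infty(\Sph_p\wedge\Sigma^\infty\Gamma).
$$

\begin{proposition}\label{calculusproposition}
The map $\Psi$ induces isomorphisms $\pi_n^s(\Gamma)\otimes\Z_p\cong\pi_n^s(\Gamma)\otimes\Z_p$.
\end{proposition}

\begin{proof}
Regard $\Psi$ as a natural transformation of functors of $M$. The Taylor towers of its source and target converge on $0$-connected spectra \cite{AK}. Their $k$th layers are
$$
\Omega^\infty(M^{\wedge k})_{h\Sigma_k}\quad\text{and}\quad\Omega^\infty(\Sph_p\wedge M^{\wedge k})_{h\Sigma_k},
$$
which are $(k-1)$-connected. By \cite{Go}, the map of $k$th layers is obtained by taking homotopy orbits of the map of multilinearized cross effects,
$$
M_1\wedge\dots\wedge M_k\to\Sph_p\wedge M_1\wedge\dots\wedge M_k.
$$
Non-equivariantly, this is multiplication by a $p$-adic integer $c_k$. If every $c_k$ is a unit, then the maps of layers are $p$-completions, and the proposition follows from the five lemma.

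To find $c_k$, take $M_i=\Sigma^\infty S^n$ with $n\geq2$ even, and let $M=M_1\vee\dots\vee M_k$. Write $x_i\in\pi_n^s(\Gamma)$ for the generators. The cross effect of the source is $\Omega^\infty\Sigma^\infty(\Omega^\infty M_1\wedge\dots\wedge\Omega^\infty M_k)$. Its bottom homotopy group is infinite cyclic, and is unchanged by multilinearization. It embeds in $\pi_{nk}\Sph[\Gamma]$ as the span of $x=x_1\cdots x_k$. Hence $\Psi(x)=c_kx$, and we may compute rationally.

The rational homology of $LB\Gamma$ is the de Rham complex $\Omega^*$ of $\Q[x_1,\dots,x_k]$, with Connes' operator as differential. The ring map $\psi$ multiplies $x_i$ by $p$. It fixes $dx_i$, which by Corollary \ref{dcorollary} is represented by constant loops. The trace of $u(x)$ is $dx$, and so
$$
(1-\psi)\,dx=(1-p^{k-1})\,dx.
$$
By the Poincar\'e lemma, the reduced rational homology of the homotopy orbits is $\widetilde\Omega^*/d\widetilde\Omega^*$, where $\widetilde\Omega^*$ is the augmentation ideal. On it the transfer is the injective map induced by $d$. Thus (\ref{bhmsquare}) gives, rationally,
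$$
\lambda_\Gamma u(x)=\pm(1-p^{k-1})\,x.
$$
The term $\sigma\tau u(x)$ is $\pm x$ for $k=1$. For $k\geq2$ it is rationally zero, since $\pi_{nk}M$ is then finite. Hence $c_1=\pm1$, and $c_k=\pm(1-p^{k-1})$ for $k\geq2$. These are all units.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groupringtheorem}]
Let $x\in\pi_n^s(\Gamma)$ satisfy $u(x)=0$. If $M$ is finite, Proposition \ref{calculusproposition} shows that $x$ vanishes in $\pi_n^s(\Gamma)\otimes\Z_p$ for every $p$. This gives $x=0$, since $\pi_n^s(\Gamma)$ is finitely generated. A general $M$ is a filtered colimit of finite $0$-connected spectra. Both $\pi_n^s(\Gamma)$ and $\K_{n+1}(\Sph[\Gamma])$ commute with such colimits, so again $x=0$.

Finally, suppose that $u(x_0+x)=0$ with $x_0\in\pi_n\Sph$ and $x\in\pi_n^s(\Gamma)$. The augmentation $\Sph[\Gamma]\to\Sph$ shows that $u(x_0)=0$ in $\K_{n+1}(\Sph)$. Then $u(x)=0$, and so $x=0$. The kernel is therefore that of the sphere spectrum, which is given by Theorem \ref{maintheorem}.
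\end{proof}

\begin{thebibliography}{LMMT}

\bibitem[Ab]{Ab} M. Abouzaid, \emph{Framed bordism and Lagrangian embeddings of exotic spheres}, Ann. of Math. 175 (2012).

\bibitem[ACGK]{ACGK} M. Abouzaid, S. Courte, S. Guillermou, T. Kragh, \emph{Twisted generating functions and the nearby Lagrangian conjecture}, Duke Math. J. 174 (2025).

\bibitem[Ad]{Ad} J. F. Adams, \emph{On the groups $J(X)$, IV}, Topology 5 (1966).

\bibitem[AK]{AK} S. Ahearn, N. Kuhn, \emph{Product and other fine structure in polynomial resolutions of mapping spaces}, Algebr. Geom. Topol. 2 (2002).

\bibitem[AG]{AG} D. \'Alvarez-Gavela, \emph{Framed bordism of Lagrangian homotopy spheres via generating functions}, arXiv:2606.02409.

\bibitem[BM1]{BM1} A. Blumberg, M. Mandell, \emph{The homotopy groups of the algebraic K-theory of the sphere spectrum}, Geom. Topol. 23 (2019).

\bibitem[BM2]{BM2} A. Blumberg, M. Mandell, \emph{The eigensplitting of the fiber of the cyclotomic trace for the sphere spectrum}, arXiv:2012.07951.

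\bibitem[B\"o]{Bo} M. B\"okstedt, \emph{The rational homotopy type of $\Omega\mathrm{Wh}^{\mathrm{Diff}}(*)$}, Lecture Notes in Math. 1051, Springer (1984).

\bibitem[BHM]{BHM} M. B\"okstedt, W. C. Hsiang, I. Madsen, \emph{The cyclotomic trace and algebraic K-theory of spaces}, Invent. Math. 111 (1993).

\bibitem[BW]{BW} M. B\"okstedt, F. Waldhausen, \emph{The map $BSG\to A(*)\to QS^0$}, Ann. of Math. Stud. 113, Princeton (1987).

\bibitem[Bou]{Bou} A. K. Bousfield, \emph{On the telescopic homotopy theory of spaces}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem[CSY]{CSY} S. Carmeli, T. Schlank, L. Yanovski, \emph{Ambidexterity in chromatic homotopy theory}, Invent. Math. 228 (2022).

\bibitem[DGM]{DGM} B. Dundas, T. Goodwillie, R. McCarthy, \emph{The local structure of algebraic K-theory}, Springer (2013).

\bibitem[EKS]{EKS} T. Ekholm, T. Kragh, I. Smith, \emph{Lagrangian exotic spheres}, J. Topol. Anal. 8 (2016).

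\bibitem[GH]{GH} T. Geisser, L. Hesselholt, \emph{The de Rham--Witt complex and $p$-adic vanishing cycles}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Go]{Go} T. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003).

\bibitem[HM]{HM} L. Hesselholt, I. Madsen, \emph{On the K-theory of finite algebras over Witt vectors of perfect fields}, Topology 36 (1997).

\bibitem[HS]{HS} M. Hovey, H. Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem[KR]{KR} S. Keidar, S. Ragimov, \emph{Twisted graded categories}, arXiv:2506.11240.

\bibitem[Ku]{Ku} N. Kuhn, \emph{A guide to telescopic functors}, Homology Homotopy Appl. 10 (2008).

\bibitem[LMMT]{LMMT} M. Land, A. Mathew, L. Meier, G. Tamme, \emph{Purity in chromatically localized algebraic K-theory}, J. Amer. Math. Soc. 37 (2024); arXiv:2001.10425.

\bibitem[MQR]{MQR} J. P. May, with F. Quinn, N. Ray and J. Tornehave, \emph{$E_\infty$ ring spaces and $E_\infty$ ring spectra}, Lecture Notes in Math. 577, Springer (1977).

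\bibitem[NS]{NS} T. Nikolaus, P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[Ol]{Ol} R. Oliver, \emph{Whitehead groups of finite groups}, London Math. Soc. Lecture Note Ser. 132, Cambridge (1988).

\bibitem[Qu]{Qu} D. Quillen, \emph{Letter from Quillen to Milnor on $\mathrm{Im}(\pi_iO\to\pi_i^s\to K_i\Z)$}, Lecture Notes in Math. 551, Springer (1976).

\bibitem[Ra]{Ra} D. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Stud. 128, Princeton (1992).

\bibitem[RW]{RW} D. Ravenel, W. S. Wilson, \emph{The Morava K-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math. 102 (1980).

\bibitem[Re]{Re} C. Rezk, \emph{The units of a ring spectrum and a logarithmic cohomology operation}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Ro1]{Ro1} J. Rognes, \emph{Two-primary algebraic K-theory of pointed spaces}, Topology 41 (2002).

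\bibitem[Ro2]{Ro2} J. Rognes, \emph{The smooth Whitehead spectrum of a point at odd regular primes}, Geom. Topol. 7 (2003).

\bibitem[Sch]{Sch} C. Schlichtkrull, \emph{Units of ring spectra and their traces in algebraic K-theory}, Geom. Topol. 8 (2004), 645--673.

\bibitem[Wa]{Wa} F. Waldhausen, \emph{Algebraic K-theory of spaces, a manifold approach}, CMS Conf. Proc. 2, Amer. Math. Soc. (1982).

\end{thebibliography}

\end{document}
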